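\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{dmlcon}{Dynamical Mordell-Lang Conjecture}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[]{Dynamical Mordell-Lang conjecture for birational maps of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dynamical Mordell-Lang conjecture, in every characteristic, for the Zariski dense two-sided orbits of any birational map of a threefold whose dynamical degrees satisfy $\la_2\neq\la_1$ and $\la_2\neq\la_1^2$.
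\end{abstract}

\maketitle

\section{Introduction}
By theorems of Faltings \cite{Fal} and Vojta \cite{Voj}, a finitely generated subgroup of a complex semiabelian variety meets each subvariety along finitely many cosets. Ghioca and Tucker predicted a similar behaviour for orbits. We recall their conjecture in the form which allows indeterminacy.

\begin{dmlcon}[\cite{GT}]
Let $f$ be a rational self-map of a complex quasiprojective variety $X$, and let $p$ be a point whose forward orbit is well defined. For every closed subset $Z\subseteq X$, the set $\{n\geq 0\mid f^n(p)\in Z\}$ consists of a finite set and finitely many arithmetic progressions.
\end{dmlcon}

The essential case is that of a Zariski dense orbit. The conjecture then says that the orbit is \emph{generic}: it meets each proper closed subset finitely many times.

\smallskip

Bell, Ghioca and Tucker settled the case of \'etale endomorphisms by $p$-adic interpolation \cite{Bell,BGT10}. Xie treated birational polynomial morphisms of $\mathbb{A}^2$ \cite{Xie14}, and then all polynomial endomorphisms of $\mathbb{A}^2$ over $\overline{\Q}$ \cite{Xie17}. In the first of these papers he found that when the dynamical degree is larger than $1$, heights and intersection theory give a proof in every characteristic. For further work in positive characteristic see \cite{Xie23,XY,CLM}. In higher dimension, results beyond the \'etale case mostly concern maps of a special shape, or curves $Z$; see for instance \cite{YZ}. For a general birational map the $p$-adic method is unavailable, since there may be no prime modulo which the orbit avoids the exceptional locus. Accordingly, genericity appears as a hypothesis in the work of Matsuzawa and Wang \cite{MW} and of Matsuzawa \cite{Mat} on the growth of heights.

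\bigskip

This article is about dimension three. Let $f:X\dashrightarrow X$ be birational. A \emph{full orbit} is a sequence of points $(p_n)_{n\in\Z}$ such that, for every $n$, the map $f$ is a local isomorphism at $p_n$ and $f(p_n)=p_{n+1}$. Thus a point has a full orbit exactly when both $f$ and $f^{-1}$ can be applied to it and to all its iterates. Denote by $\la_1$ and $\la_2$ the dynamical degrees of $f$ (see Section \ref{secdeg}). One always has $\la_2\leq\la_1^2$.

\begin{thmA}
Let $X$ be a quasiprojective variety of dimension $3$ over an algebraically closed field of any characteristic. Let $f:X\dashrightarrow X$ be a birational map with
$$\la_2\neq\la_1\quad\text{and}\quad\la_2\neq\la_1^2,$$
and let $(p_n)_{n\in\Z}$ be a Zariski dense full orbit. Then the set $\{n\geq 0\mid p_n\in Z\}$ is finite for every proper closed subset $Z$ of $X$.
\end{thmA}

The only hypothesis on $f$ is numerical. In particular we need no algebraically stable model and no attracting point, and we assume nothing about the heights of the $p_n$. For example, let $g$ be a Cremona transformation of $\PP^3_{\mathbb{C}}$ of degree $d$ whose inverse has degree $e$. Its composition with a very general linear map has $\la_1=d$ and $\la_2=e$, so the theorem applies to it unless $e=d$ or $e=d^2$. For automorphisms every orbit is full, and we obtain a positive characteristic counterpart of \cite{BGT10}. An example is $(x,y,z)\mapsto(y,z,x+y^2z)$, for which $\la_1=2$ and $\la_2=1+\sqrt2$.

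Theorem A falls short of the whole conjecture for birational maps of threefolds. It says nothing about orbits which are defined only in forward time, or which are not dense, and it leaves out two values of $\la_2$. When $\la_2=\la_1$ the statement is false in characteristic $\ell>0$. Indeed, over $\mathbb{F}_\ell(s,t)$ the dense orbit $(t^n,(1-t)^n,s^n)$ lies on $\{x+y=1\}$ whenever $n$ is a power of $\ell$. The case $\la_2=\la_1^2$ contains, for monomial maps, the Skolem-Mahler-Lech theorem for certain recurrences with two dominant roots, and our method does not reach it.

\medskip

Let $h\geq1$ be an ample height over a finitely generated field of definition (see Section \ref{secheight}).

\begin{corB}
In the situation of Theorem A, the limit $\lim_{n\to+\infty}h(p_n)^{1/n}$ exists. It equals $\la_1$ if $\la_1>\la_2$, and it equals $\la_1$ or $\la_2/\la_1$ if $\la_1<\la_2$.
\end{corB}

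The Kawaguchi-Silverman conjecture \cite{KS} predicts that the value $\la_2/\la_1$ never occurs. We cannot exclude it, and a large part of the proof of Theorem A deals with this possibility.

\bigskip

Let us describe the proof. Fix a very ample divisor $L$ and set $L_m=(f^m)^*L$. Suppose that a sequence of points $p_{n_k}$ is generic in a surface $V$. The limits $a_m$ of the ratios $h(p_{n_k+m})/h(p_{n_k})$ are then the intersection numbers of the $L_m$ with a nef class on $V$. We say that the sequence $(a_m)$ is \emph{nef on $V$} (Definition \ref{defnef}). The main step is the following statement, in which heights do not appear.

\begin{thm}\label{surface}
In the situation of Theorem A, assume that $\la_1<\la_2$, and fix $\tau$ with $\sqrt{\la_2}<\tau<\la_1$. Let $V$ be a surface which contains $p_n$ for infinitely many $n\geq0$. Then no nef sequence on $V$ satisfies either of the following conditions as $m\to+\infty$:
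\begin{itemize}
\item[(i)] $a_{-m}=O(\tau^{-m})$;
\item[(ii)] $a_m=O(\tau^m)$ and $a_{-m}=O(1)$.
\end{itemize}
\end{thm}

Two visits to $V$ at distance $l$ give a curve $C\subseteq V\cap f^{-l}(V)$ through a point of the orbit. Under (i), B\'ezout's theorem makes the backward images of $C$ grow too slowly. Under (ii), the Hodge index theorem forces $L_m|_V$ and $L_{-m}|_V$ to become proportional, so the forward and backward growth of a curve in $V$ must balance. They cannot balance for both $C$ and $f^l(C)$.

It remains to show that the limits $a_m$ satisfy (i) or (ii). We use the recursive inequalities of \cite{MW} and \cite{Xie24}. These hold only outside a closed subset, which the orbit might visit infinitely often. Xie met the same difficulty on surfaces in \cite{Xie24}. Here we show that a lasting drop in the growth rate of the heights would produce a sequence of the kind excluded by Theorem \ref{surface}.

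\bigskip

There are 7 sections. Section \ref{secbasic} collects facts on orbits, degrees and heights. Section \ref{seclimit} studies limits of ratios of heights. Section \ref{seceasy} proves Theorem A when $\la_1>\la_2$; we later apply this case to $f^{-1}$. Section \ref{secgrowth} determines the growth of curves and surfaces through the orbit. Theorem \ref{surface} is proved in Section \ref{secsurface}, and Theorem A and Corollary B in Section \ref{secproof}.

\section{Notations and basics}\label{secbasic}
Varieties, curves and surfaces are irreducible. Throughout, $f$ is a birational self-map of a threefold $X$ over an algebraically closed field $k$, and $(p_n)_{n\in\Z}$ is a Zariski dense full orbit. The letter $A$ denotes a positive constant which may change from line to line.

\subsection{Full orbits}
If a subvariety $W$ contains a point of the orbit, then $f^n$ maps $W$ birationally onto a subvariety, which we denote by $W_n$.

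\begin{lem}\label{orbit}
The following properties hold.
\begin{itemize}
\item[(i)] The $p_n$ are pairwise distinct smooth points of $X$.
\item[(ii)] If $W\neq X$ is a subvariety through a point of the orbit, then the $W_n$, $n\in\Z$, are pairwise distinct.
\item[(iii)] If $Z\neq X$ is closed, then $\{n\geq0\mid p_n\in Z\}$ has density zero.
\end{itemize}
\end{lem}
\begin{proof}
The orbit is infinite and contains a smooth point, and $f$ is a local isomorphism along it. This gives (i).

Endow $O=\{p_n\mid n\in\Z\}$ with the topology induced by $X$. It is an irreducible Noetherian space on which $f$ acts as a homeomorphism. Let $F\subseteq O$ be the closure of $\{p_{a+bn}\mid n\geq0\}$, where $b\geq1$. The chain $F\supseteq f^b(F)\supseteq f^{2b}(F)\supseteq\cdots$ is stationary, so $f^b(F)=F$. Hence $O=\bigcup_{0\leq i<b}f^i(F)$, and $F=O$. Thus every progression of the orbit is dense in $X$, which implies (ii).

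For a continuous self-map of a Noetherian space, the set of times at which an orbit visits a closed subset is the union of finitely many arithmetic progressions and a set of density zero \cite{BGT15}. Applied to $O$, this gives (iii).
\end{proof}

After compactifying and normalizing, we assume that $X\subseteq\PP^r$ is normal and projective. Let $L$ be the hyperplane class.

\subsection{Degrees}\label{secdeg}
For a finite set $J\subseteq\Z$ containing $0$, let $Y$ be the normalization of the graph of $(f^j)_{j\in J}$, and let $\pi_j:Y\to X$ be the morphism induced by $f^j$. Each $\pi_j$ is an isomorphism above the points of the orbit, and we use $\pi_0$ to view them in $Y$. The divisors $L_j:=\pi_j^*L$ are big and base point free. Their intersection numbers do not depend on $J$, and do not change when all indices are shifted. Set
$$d_m:=(L_m\cdot L_0^2),\qquad m\in\Z.$$
The dynamical degrees are $\la_1=\lim d_m^{1/m}$ and $\la_2=\lim d_{-m}^{1/m}$, where $m\to+\infty$. The limits exist, are at least $1$, and are birational invariants. The numbers
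$$\mu_1:=\la_1,\qquad\mu_2:=\la_2/\la_1,\qquad\mu_3:=1/\la_2$$
satisfy $\mu_1\geq\mu_2\geq\mu_3$ (see \cite{Dang,Tru}). Replacing $f$ by $f^{-1}$ exchanges $\la_1$ and $\la_2$.

For a subvariety $W$ through a point of the orbit, intersection numbers with the $L_j$ are computed on its strict transform in $Y$. In particular $(L_j^{\dim W}\cdot W)=\deg W_j$.

We use two standard inequalities. If $D,D',D''$ are nef classes on a projective surface, the Hodge index theorem gives
\begin{equation}\label{hodge}
(D^2)(D'\cdot D'')\leq2(D\cdot D')(D\cdot D'').
\end{equation}
Siu's criterion says that if $D,D'$ are nef $\Q$-divisors on a projective variety of dimension $n$ and $(D^n)>n(D^{n-1}\cdot D')$, then $D-D'$ is big. See \cite[Theorem 2.2.15]{Laz}, and \cite{Cut} for arbitrary fields.

\begin{lem}\label{transfer}
For all $j,m,a\in\Z$, the divisor $d_mL_j-L_{j+m}$ is linearly equivalent to an effective divisor which does not pass through $p_a$.
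\end{lem}
\begin{proof}
After a shift we may assume that $j=0$. Choose a hyperplane $H$ which contains neither $p_{a+m}$ nor the image under $\pi_m$ of a $\pi_0$-exceptional prime divisor. Write $\pi_m^*H=\sum e_iD_i$ with $D_i$ prime. The $\pi_0(D_i)$ are surfaces which miss $p_a$, and $\sum e_i\deg\pi_0(D_i)=d_m$. A projective variety of degree $\delta$ is set-theoretically cut out by forms of degree $\delta$. So there is a form $F_i$ of degree $\deg\pi_0(D_i)$ which vanishes on $\pi_0(D_i)$ but not at $p_a$. The divisor $\pi_0^*\operatorname{div}(\prod F_i^{e_i})-\pi_m^*H$ has the required properties.
\end{proof}

In particular, for a curve $C$ and a surface $V$ which meet the orbit,
\begin{equation}\label{upper}
\deg C_{j+m}\leq d_m\deg C_j,\qquad(L_i\cdot L_{j+m}\cdot V)\leq d_m(L_i\cdot L_j\cdot V).
\end{equation}

The next result is a case of Xie's recursive inequalities \cite{Xie24}. In dimension three the proof is short, and we include it.

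\begin{pro}\label{big}
Let $i\in\{1,2\}$, and let $\sigma,\tau$ be rational numbers with $\mu_{i+1}<\sigma\leq\tau<\mu_i$. For all large $m$, the $\Q$-divisor
$$\tau^{-m}L_m+\sigma^mL_{-m}-4L_0$$
is big.
\end{pr\string o}
\begin{proof}
The case $i=2$ is the case $i=1$ for $f^{-1}$, with $(\sigma,\tau)$ replaced by $(1/\tau,1/\sigma)$. So let $i=1$ and $M=\tau^{-m}L_m+\sigma^mL_{-m}$. We have $(M^3)\geq\tau^{-m}\sigma^{2m}d_{2m}$. Lemma \ref{transfer} gives $(L_m\cdot L_{-m}\cdot L_0)\leq d_md_{-m}$, so
$$(M^2\cdot L_0)\leq\tau^{-2m}d_{-m}+2\tau^{-m}\sigma^md_md_{-m}+\sigma^{2m}d_m.$$
Divide the three terms by $\tau^{-m}\sigma^{2m}d_{2m}$ and take $m$-th roots. The limits are
$$\frac{\mu_2}{\mu_1\tau\sigma^2},\qquad\frac{\mu_2}{\sigma},\qquad\frac{\tau}{\mu_1}.$$
All three are less than $1$; for the first, note that $\mu_1\tau\sigma^2>\mu_1\mu_2^2\mu_3=\mu_2$. Hence $(M^3)>12(M^2\cdot L_0)$ for large $m$, and Siu's criterion applies.
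\end{proof}

For such $\sigma,\tau,m$, we fix an effective $\Q$-divisor which is $\Q$-linearly equivalent to the divisor of the proposition. We denote by $Z(\sigma,\tau,m)\subsetneq X$ the image of its support under $\pi_0$. The proposition will be combined with the following observation, which is proved by an immediate induction.

\begin{lem}\label{recursion}
Let $0<\sigma\leq\tau$, and let $u_0,u_1,\dots$ be positive numbers with $2u_j\leq\tau^{-m}u_{j+1}+\sigma^mu_{j-1}$ for all $j\geq1$. If $u_i\geq\sigma^mu_{i-1}$ for some $i\geq1$, then $u_{j+1}\geq\tau^mu_j$ for all $j\geq i$.
\end{lem}

\subsection{Heights}\label{secheight}
Let $K\subseteq k$ be a finitely generated field over which $X\subseteq\PP^r$, $f$ and $p_0$ are defined. It is infinite, because the orbit is. The Zariski closure of any part of the orbit is defined over $K$, so we may assume that $k=\overline K$.

There is a theory of heights over $\overline K$ which has the Northcott property for $K$-points. In characteristic $0$ we take the heights of Weil and Moriwaki \cite{Mor}. In positive characteristic we view $K$ as the function field of a polarized normal projective variety over a finite field \cite{BG}. The height $h_D$ attached to a Cartier divisor $D$ on a projective variety is additive, functorial and invariant under linear equivalence, up to bounded functions. If $D$ is effective, then $h_D$ is bounded below outside the support of $D$.

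Choose $h=h_L\geq1$ and set $h_n:=h(p_n)$. By the Northcott property, $h_n\to\infty$. On their domains of definition, $f$ and $f^{-1}$ are given by finitely many tuples of forms. Hence
\begin{equation}\label{bounded}
A^{-1}\leq h_{n+1}/h_n\leq A\qquad\text{for all }n.
\end{equation}
If $p_n\notin Z(\sigma,\tau,m)$, then
\begin{equation}\label{heightrec}
4h_n\leq\tau^{-m}h_{n+m}+\sigma^mh_{n-m}+O(1).
\end{equation}

\section{Limits of ratios of heights}\label{seclimit}
\subsection{Profiles}
\begin{defi}
A \emph{profile} is a pair $(V,(a_m)_{m\in\Z})$, where $V$ is a subvariety of $X$, for which there are positive integers $n_1<n_2<\cdots$ with the following properties. The points $p_{n_k}$ lie in $V$, each proper closed subset of $V$ contains only finitely many of them, and $h_{n_k+m}/h_{n_k}\to a_m$ for every $m\in\Z$.
\end{defi}

Every infinite set of positive integers contains a sequence which defines a profile. Indeed, choose $V$ minimal among the closed sets which contain infinitely many of the corresponding points, and then extract a diagonal subsequence using \eqref{bounded}. Note that $\dim V\geq1$. Theorem A amounts to saying that $V=X$ for every profile.

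Let $V$ be a surface which meets the orbit. By a \emph{model} of $V$ we mean a smooth projective surface $S$ with a birational morphism to $V$. We say that $L_j$ \emph{lives on} $S$ if $f^j$ induces a morphism $S\to X$. Any finite set of the $L_j$ lives on some model.

\begin{defi}\label{defnef}
A sequence $(a_m)_{m\in\Z}$ with $a_0=1$ is \emph{nef on $V$} if every model $S$ of $V$ carries a nef class $y\in N^1(S)_\R$ such that $(y\cdot L_m)=a_m$ whenever $L_m$ lives on $S$.
\end{defi}

The construction of a curve class from a limit of heights in the next proof is familiar from the theory of globally valued fields of Ben Yaacov and Hrushovski.

\begin{lem}\label{profile}
Let $(V,(a_m))$ be a profile.
\begin{itemize}
\item[(i)] If $V$ is a curve, then $a_m=\deg V_m/\deg V$. In particular $\inf_ma_m>0$.
\item[(ii)] If $V$ is a surface, then $(a_m)$ is nef on $V$.
\item[(iii)] If $V=X$, then $4\leq\tau^{-m}a_m+\sigma^ma_{-m}$ for $\sigma,\tau,m$ as in Proposition \ref{big}.
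\end{itemize}
\end{lem}
\begin{proof}
Assertion (iii) follows from \eqref{heightrec}. In the other cases, let $S\to V$ be a birational morphism with $S$ smooth and projective. For large $k$ the point $p_{n_k}$ lifts uniquely to $S$. Fix a nonprincipal ultrafilter, and for a divisor $D$ on $S$ let $y(D)$ be the limit along it of $h_D(p_{n_k})/h_{n_k}$. This limit is finite, because $NL_0\pm D$ is big for large $N$.

The map $y$ is additive. It is nonnegative on effective divisors, since the $p_{n_k}$ eventually leave their supports and $h_{n_k}\to\infty$. If $D$ is numerically trivial, then $L_0+tD$ is big for all $t\in\Z$, so $y(D)=0$. Finally $y(L_m)=a_m$ whenever $f^m$ induces a morphism on $S$.

If $S$ is a curve, then $y$ is a multiple of the degree, which gives (i). If $S$ is a surface, then $y$ is intersection with a nef class, which gives (ii).
\end{proof}

\subsection{A dichotomy}
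Let $\tau>1$. We call the orbit \emph{$\tau$-fast} if $h_{n+m}\geq A^{-1}\tau^mh_n$ for some $A$ and all $n,m\geq0$. We call it \emph{$\tau$-slow} if $h_{n+m}\leq A\tau^mh_n$ for some $A$ and all $n,m\geq0$. A \emph{$\tau$-peak} is a profile with $a_m\leq\tau^m$ for all $m\in\Z$.

The first assertion below uses a scalar version of an argument of Sacker and Sell \cite{SS}.

\begin{pro}\label{dichotomy}
Let $\tau>1$ be a rational number with $\mu_{i+1}<\tau<\mu_i$ for some $i\in\{1,2\}$. Assume that there is no $\tau$-peak with $\dim V=2$. Then the orbit is $\tau$-fast or $\tau$-slow. If moreover $\mu_{i+1}<1$, then it is $\tau$-fast.
\end{pro}
\begin{proof}
There is no $\tau$-peak on a curve by Lemma \ref{profile} (i), and none on $X$ by Lemma \ref{profile} (iii) with $\sigma=\tau$. So there is no $\tau$-peak at all.

Set $v_n=\log h_n-n\log\tau$. By \eqref{bounded}, $|v_{n+1}-v_n|\leq A$. Suppose that the orbit is neither $\tau$-fast nor $\tau$-slow. Then the differences $v_{n'}-v_n$ with $n<n'$ are unbounded above and below, and this remains true on every tail of the sequence. So for each $R>0$ there are $0\leq j_1<j_2<j_3<j_4$ with
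$$v_{j_2}\geq v_{j_1}+R\qquad\text{and}\qquad v_{j_3}\geq v_{j_4}+R.$$
Let $n(R)$ be a point of $[j_1,j_4]$ at which $v$ is largest. Its distance to both ends is at least $R/A$. Hence $h_{n(R)+m}\leq\tau^mh_{n(R)}$ for $|m|\leq R/A$. Letting $R\to\infty$ and extracting a subsequence, we get a $\tau$-peak. This contradiction proves the first assertion.

Now suppose that $\mu_{i+1}<1$ and that the orbit is $\tau$-slow. Pick a rational number $\tau'\in(\tau,\mu_i)$. Take $m$ so large that Proposition \ref{big} applies to $(1,\tau')$ and that $h_{n+m}\leq\tau'^mh_n$ for all $n\geq0$. If $n$ is large and $p_n\notin Z(1,\tau',m)$, then \eqref{heightrec} gives $h_n\leq h_{n-m}/2$. By Lemma \ref{orbit} (iii), this holds for a set of $n$ of density one. For the other $n$, the ratio $h_n/h_{n-m}$ is bounded. Therefore
$$\sum_{n=N-m+1}^N\log h_n-\sum_{n=0}^{m-1}\log h_n=\sum_{n=m}^N\log\frac{h_n}{h_{n-m}}\longrightarrow-\infty,$$
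which contradicts $h_n\geq1$.
\end{proof}

\section{The case $\la_1>\la_2$}\label{seceasy}
\begin{lem}\label{degV}
If $(a_m)$ is nef on a surface $V$, then $\deg V_m\leq2a_md_m\deg V$ for all $m\in\Z$.
\end{lem}
\begin{proof}
Work on a model of $V$ on which $L_m$ lives. By \eqref{hodge},
$$(L_m^2)(y\cdot L_0)\leq2(L_m\cdot y)(L_m\cdot L_0),$$
and $(L_m\cdot L_0)\leq d_m\deg V$ by \eqref{upper}.
\end{proof}

\begin{pro}\label{easy}
Theorem A holds when $\la_1>\la_2$.
\end{pro}
\begin{proof}
Here $\mu_2<1$. Pick a rational number $\tau$ with $\la_2<\tau<\la_1$. No nef sequence on a surface $V$ satisfies $a_{-m}=O(\tau^{-m})$ as $m\to+\infty$, for Lemma \ref{degV} would give $\deg V_{-m}\to0$. In particular there is no $\tau$-peak on a surface, and the orbit is $\tau$-fast by Proposition \ref{dichotomy}.

Consequently every profile satisfies $a_{-m}=O(\tau^{-m})$. So $V$ is not a surface, and it is not a curve by Lemma \ref{profile} (i).
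\end{proof}

\section{Growth of curves and surfaces when $\la_1<\la_2$}\label{secgrowth}
In this section and the next one we assume that $\la_1<\la_2<\la_1^2$, that is,
$$\mu_1>\mu_2>1>\mu_3.$$
The corresponding numbers for $f^{-1}$ are $\la_2>1/\mu_2>1/\mu_1$. Proposition \ref{easy} applies to $f^{-1}$, so each proper closed subset of $X$ contains $p_{-j}$ for only finitely many $j\geq0$. This gives an estimate which is uniform over all curves through a given point of the orbit.

\begin{lem}\label{curve}
Fix $a\in\Z$. There is a constant $K_0>0$ with the following property. For each $\tau\in(0,\la_2)$ there is $A>0$ such that every curve $C$ through $p_a$ satisfies
$$\deg C_{-j'}\geq A^{-1}\tau^{j'-j}\deg C_{-j}\qquad\text{for }j'\geq j\geq K_0\log\deg C+A.$$
\end{lem}
\begin{proof}
Fix a rational number $\sigma\in(1/\mu_2,1)$ and set $K_0=1/|\log\sigma|$. We may assume that $\tau$ is rational and at least $1$. Let $m$ and $Z=Z(\sigma,\tau,m)$ be given by Proposition \ref{big} for $f^{-1}$. Choose $j_0\geq0$ such that $p_{a-j}\notin Z$ for $j\geq j_0$. For these $j$ we have $C_{-j}\not\subseteq Z$. So the numbers $u_i=\deg C_{-j_0-im}$ satisfy the hypothesis of Lemma \ref{recursion}.

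Since $u_i\geq1$ and $\sigma<1$, there is a first index $i\geq1$ with $u_i\geq\sigma^mu_{i-1}$, and it satisfies $\sigma^{m(i-1)}u_0\geq1$. By \eqref{upper} we have $u_0\leq d_{-j_0}\deg C$. Hence $j_0+im\leq K_0\log\deg C+A$. From this index on, $u_{i'+1}\geq\tau^mu_{i'}$. The times outside the progression $j_0+m\Z$ are handled by \eqref{upper}.
\end{proof}

Set $\rho_n=\la_1^n$ and $\rho_{-n}=\la_2^n$ for $n\geq0$. Thus $d_n=\rho_ne^{o(|n|)}$ as $n\to\pm\infty$.

\begin{pro}\label{rates}
Let $V$ be a surface which meets the orbit, and set $\alpha_n=(L_0\cdot L_n\cdot V)$. Then $\alpha_n=\rho_ne^{o(|n|)}$ as $n\to\pm\infty$.
\end{pro}
\begin{proof}
The statement is numerical, so in this proof we may assume that $k$ is uncountable. Put $\beta(i,j)=(L_i\cdot L_j\cdot V)$, which is a positive integer. By \eqref{upper}, we have $\alpha_n\leq d_n\alpha_0$, and the ratios $\alpha_{n+1}/\alpha_n$ are bounded above and below. So it is enough to prove lower bounds along arithmetic progressions. By Lemma \ref{orbit} (ii), each proper closed subset of $X$ contains only finitely many of the $V_n$.

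For $n\to-\infty$, the proof of Lemma \ref{curve} applies to $u_i=\alpha_{-j_0-im}$, where $j_0$ is chosen so that $V_{-j}\not\subseteq Z$ for $j\geq j_0$. It shows that $\liminf_{j\to+\infty}\alpha_{-j}^{1/j}\geq\la_2$.

\smallskip

For $n\to+\infty$, fix a rational number $\tau\in(\mu_2,\mu_1)$, and let $m$ be large. On the variety $Y$ attached to $J=\{-m,0,m\}$, set
$$M=\frac{L_m}{d_m}+\frac{L_{-m}}{d_{-m}},\qquad\theta_m=\frac{d_{-2m}}{d_{-m}^2}=e^{o(m)}.$$
Apply \eqref{hodge} to $(D,D',D'')=(L_0,L_m,L_{-m})$ on the pull-back under $\pi_m$ of a general hyperplane. This gives
$$d_md_{-2m}\leq2d_{-m}(L_m\cdot L_0\cdot L_{-m}).$$
Hence $(M^2\cdot L_0)\geq\theta_m$, while $(M\cdot L_0^2)=2$.

Let $H\subseteq Y$ be the pull-back under $\pi_0$ of a very general hyperplane. It is a surface. By Siu's criterion, $M-\frac{\theta_m}{5}L_0$ is big on $H$, so it has nonnegative degree on all but finitely many curves of $H$. Only countably many curves of $Y$ lie on the strict transforms of two different $V_n$, and $H$ contains none of them. It follows that $((M-\frac{\theta_m}{5}L_0)\cdot L_0\cdot V_n)\geq0$ for all large $n$. In other words,
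\begin{equation}\label{twosided}
\frac{\theta_m}{5}\beta(n,n)\leq\frac{\beta(n,n+m)}{d_m}+\frac{\beta(n,n-m)}{d_{-m}}.
\end{equation}

As the $\beta(n,n)$ are positive integers, there are arbitrarily large $n$ with $\beta(n-m,n-m)\leq\beta(n,n)$. Fix such an $n$, so large that \eqref{twosided} holds and $V_j\not\subseteq Z(\tau,\tau,m)$ for $j\geq n$. By \eqref{upper} we have $\beta(n,n-m)\leq d_m\beta(n,n)$. So \eqref{twosided} gives
$$\beta(n,n+m)\geq d_m\Big(\frac{\theta_m}{5}-\frac{d_m}{d_{-m}}\Big)\beta(n,n)\geq\tau^m\beta(n,n).$$
The last inequality holds for large $m$, because $\tau<\la_1<\la_2$.

Now Lemma \ref{recursion}, with $\sigma=\tau$, applies to $u_j=\beta(n,n+jm)$ and shows that $u_j\geq\tau^{jm}$. Since $u_j\leq d_n\alpha_{n+jm}$ by \eqref{upper}, we conclude by letting $\tau$ tend to $\la_1$.
\end{proof}

\section{Surfaces which are visited infinitely often}\label{secsurface}
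We now prove Theorem \ref{surface}. Let $\tau$ and $V$ be as in its statement, and let $(a_m)$ be nef on $V$.

Fix $a$ with $p_a\in V$. There are infinitely many $l>0$ such that $p_{a+l}\in V$. For each of them, $V$ and $V_{-l}$ are distinct surfaces through the smooth point $p_a$ of $X$. So we may choose a curve $C$, depending on $l$, with
\begin{equation}\label{defC}
p_a\in C\subseteq V\cap V_{-l}.
\end{equation}
For every $j\in\Z$, the curve $C_j$ is an irreducible component of $V_j\cap V_{j-l}$. B\'ezout's theorem in $\PP^r$ \cite[Example 12.3.1]{Ful} gives
\begin{equation}\label{bezout}
\deg C_j\leq\deg V_j\cdot\deg V_{j-l}.
\end{equation}

\subsection{Condition (i)}
Assume that (i) holds, and fix one value of $l$. By Lemma \ref{degV} and \eqref{bezout},
$$\limsup_{j\to+\infty}(\deg C_{-j})^{1/j}\leq(\la_2/\tau)^2<\la_2.$$
This contradicts Lemma \ref{curve}.

\subsection{Comparing forward and backward degrees}
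Assume from now on that (ii) holds. For a curve $\Gamma$ which meets the orbit, set
$$g_j(\Gamma):=\deg\Gamma_j/\rho_j,\qquad j\in\Z.$$

\begin{pro}\label{compare}
There is an integer $K_1\geq1$ with the following property. For each $\varepsilon>0$ there is $A>0$ such that
$$g_n(\Gamma)\leq Ae^{\varepsilon n}g_{-m}(\Gamma)\qquad\text{and}\qquad g_{-n}(\Gamma)\leq Ae^{\varepsilon n}g_m(\Gamma)$$
for every curve $\Gamma\subseteq V$ which meets the orbit, every $m\geq0$ and every $n\geq K_1(m+\log\deg\Gamma)$.
\end{pro}
\begin{proof}
On any model $S$ of $V$, the Hodge index theorem shows that
$$\|D\|^2:=\frac{(D\cdot L_0)^2}{(L_0^2)}-(D^2)$$
defines a seminorm on $N^1(S)_\R$. It is preserved by pull-back to higher models. Moreover $|(D\cdot D')|\leq\|D\|\|D'\|$ whenever $(D\cdot L_0)=0$.

\smallskip
\emph{Step 1. The classes $L_n$ and $L_{-n}$ are almost proportional.}
Take a model on which both live, and let $y$ be as in Definition \ref{defnef}. The classes $y$ and $L_{\pm n}/\alpha_{\pm n}$ are nef and have intersection number $1$ with $L_0$. Hence
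$$\Big\|\frac{L_{\pm n}}{\alpha_{\pm n}}-y\Big\|^2\leq\frac{2a_{\pm n}}{\alpha_{\pm n}}.$$
By (ii) and Proposition \ref{rates}, the right side decays exponentially for both signs. So there is $\kappa>0$ such that
\begin{equation}\label{close}
\Big\|\frac{L_n}{\alpha_n}-\frac{L_{-n}}{\alpha_{-n}}\Big\|\leq Ae^{-\kappa n}\qquad\text{for all }n\geq0.
\end{equation}

\smallskip
\emph{Step 2. The norm of $\Gamma$ on an intermediate model.}
Fix once and for all a model $S'$ of $V$. Choose a curve $\Gamma'\subseteq S'$ which maps onto $\Gamma$, say with degree $e$, and put $c_j=e\deg\Gamma_j$. On any higher model on which $L_j$ lives, $c_j$ is the degree of $L_j$ on the strict transform of $\Gamma'$.

We have $-(\Gamma'^2)\leq Ac_0^2$, with $A$ independent of $\Gamma$. Indeed, $L_0$ is big on $S'$ and $c_0\geq1$, so the degree of $\Gamma'$ for a fixed ample class is $O(c_0)$. Moreover the effective classes of ample degree $1$ form a bounded subset of $N^1(S')_\R$.

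Fix a sign $s=\pm1$. Let $\nu:S''\to S'$ be obtained by successively blowing up the base points of the linear system which defines $f^{-sm}:S'\dashrightarrow\PP^r$. Let $\Gamma''$ be the strict transform of $\Gamma'$, and let the $E_q$ be the total transforms of the exceptional curves. Write
$$L_{-sm}=\nu^*D-\sum b_qE_q,\qquad\Gamma''=\nu^*\Gamma'-\sum m_qE_q,$$
where $D=\nu_*L_{-sm}$, $b_q\geq1$ and $m_q\geq0$.

By Lemma \ref{transfer}, $d_{-sm}L_0-D$ is equivalent to an effective divisor on $S'$ which does not contain $\Gamma'$. Since $(L_{-sm}\cdot\Gamma'')\geq0$, we get
$$\sum m_q\leq\sum b_qm_q\leq(D\cdot\Gamma')\leq d_{-sm}c_0.$$
As $(\Gamma''^2)=(\Gamma'^2)-\sum m_q^2$, it follows that
\begin{equation}\label{normcurve}
\|\Gamma''\|\leq Ad_{-sm}c_0.
\end{equation}
This bound does not involve $n$.

\smallskip
\emph{Step 3. Conclusion.}
Let $n\geq m$, and let $\psi:S\to S''$ be a model on which $L_n$ and $L_{-n}$ live. Since $L_{sn}$ is nef,
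$$(L_{sn}\cdot\psi^*\Gamma'')\geq c_{sn}.$$
By Lemma \ref{transfer}, $d_{-s(n-m)}L_{-sm}-\psi_*L_{-sn}$ is equivalent to an effective divisor on $S''$ which does not contain $\Gamma''$. Hence
$$(L_{-sn}\cdot\psi^*\Gamma'')\leq d_{-s(n-m)}c_{-sm}.$$
Together with \eqref{close} and \eqref{normcurve}, these two inequalities give
$$\frac{c_{sn}}{\alpha_{sn}}\leq\frac{d_{-s(n-m)}}{\alpha_{-sn}}c_{-sm}+Ae^{-\kappa n}d_{-sm}c_0.$$
Divide by the degree of $\Gamma'\to\Gamma$ and use Proposition \ref{rates}. For each $\varepsilon>0$ we obtain a constant $A$, independent of $\Gamma$, $m$ and $n$, such that
$$g_{sn}(\Gamma)\leq Ae^{\varepsilon n}\big(g_{-sm}(\Gamma)+e^{-\kappa n}\la_2^m\deg\Gamma\big).$$
We have $g_{-sm}(\Gamma)\geq\la_2^{-m}$. So the second term in the bracket is at most the first as soon as $\kappa n\geq2m\log\la_2+\log\deg\Gamma$. This determines $K_1$.
\end{proof}

\subsection{Condition (ii)}
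Let $l$ be large and let $C$ be as in \eqref{defC}. Both $C$ and $C_l$ lie in $V$. By \eqref{upper} we have $\deg V_{\pm l}\leq d_{\pm l}^2\deg V$. So \eqref{bezout} gives a constant $K_2$, independent of $l$, such that
$$\log\deg C\leq K_2l,\qquad\log\deg C_l\leq K_2l.$$
Fix an integer $T>\max(K_2,K_0K_2)$, and set
$$n_1=K_1(2T+1)l,\qquad n_2=K_1(n_1+l+Tl).$$
The ratios $n_1/l$ and $n_2/l$ are constants. Choose $\varepsilon>0$, independent of $l$, such that
\begin{equation}\label{eps}
\varepsilon(n_1+2n_2)/l<\log(\la_1\la_2).
\end{equation}
In what follows, $A$ depends on $\varepsilon$ but not on $l$.

By the definition of $g_j$,
$$g_{n_1}(C_l)=\la_1^l\,g_{n_1+l}(C),\qquad g_{-(T+1)l}(C_l)=\la_2^{-l}g_{-Tl}(C).$$
So the first inequality of Proposition \ref{compare}, applied to $C_l$ with $m=(T+1)l$, reads
$$g_{n_1+l}(C)\leq Ae^{\varepsilon n_1}(\la_1\la_2)^{-l}g_{-Tl}(C).$$
The second one, applied to $C$ with $m=n_1+l$, gives
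$$g_{-n_2}(C)\leq Ae^{\varepsilon n_2}g_{n_1+l}(C).$$
Finally, since $T>K_0K_2$, for large $l$ we may apply Lemma \ref{curve} with the rate $\la_2e^{-\varepsilon}$ to the times $Tl\leq n_2$. It gives
$$g_{-Tl}(C)\leq Ae^{\varepsilon n_2}g_{-n_2}(C).$$
Multiplying the three inequalities, we find that
$$(\la_1\la_2)^l\leq Ae^{\varepsilon(n_1+2n_2)}$$
for infinitely many $l$. This contradicts \eqref{eps}, and Theorem \ref{surface} is proved.\qed

\section{Proof of Theorem A}\label{secproof}
By Proposition \ref{easy}, we may assume that $\la_1<\la_2<\la_1^2$. Then $1<\mu_2<\sqrt{\la_2}<\mu_1$. Choose rational numbers $\tau',\tau$ with
$$1<\tau'<\mu_2,\qquad\sqrt{\la_2}<\tau<\mu_1.$$
By Lemma \ref{profile} (ii), Theorem \ref{surface} applies to every profile with $\dim V=2$. A $\tau$-peak on a surface would satisfy condition (i), and a $\tau'$-peak on a surface would satisfy condition (ii). So neither exists. By Proposition \ref{dichotomy}, the orbit is $\tau'$-fast, and it is either $\tau$-fast or $\tau$-slow.

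Let $(V,(a_m))$ be a profile. Since the orbit is $\tau'$-fast, $a_{-m}\to0$ as $m\to+\infty$. Hence $V$ is not a curve, by Lemma \ref{profile} (i). If the orbit is $\tau$-fast, then $(a_m)$ satisfies condition (i). If it is $\tau$-slow, then $(a_m)$ satisfies condition (ii). In both cases, Theorem \ref{surface} shows that $V$ is not a surface. So $V=X$, as required.\qed

\begin{proof}[Proof of Corollary B]
Let $\underline\alpha$ and $\overline\alpha$ be the lower and upper limits of $h_n^{1/n}$. By Lemma \ref{transfer} and Theorem A, for each $m\geq1$ we have $h_{n+m}\leq d_mh_n+O(1)$ for all large $n$. Hence $1\leq\underline\alpha\leq\overline\alpha\leq\mu_1$.

Let $i$ be such that $\mu_{i+1}<\mu_i$, and let $\sigma,\tau,m$ be as in Proposition \ref{big}. By Theorem A, \eqref{heightrec} holds for all large $n$. Since $h_n\to\infty$, Lemma \ref{recursion} and \eqref{bounded} show that $\underline\alpha\geq\tau$ or $\overline\alpha\leq\sigma$. Letting $\tau\to\mu_i$ and $\sigma\to\mu_{i+1}$, we get
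$$\underline\alpha\geq\mu_i\qquad\text{or}\qquad\overline\alpha\leq\mu_{i+1}.$$
If $\la_1>\la_2$, then $\mu_2<1$, and the case $i=1$ gives $\underline\alpha=\overline\alpha=\mu_1$. If $\la_1<\la_2$, the case $i=2$ gives $\underline\alpha\geq\mu_2$. The case $i=1$ then shows that $\underline\alpha=\overline\alpha\in\{\mu_1,\mu_2\}$.
\end{proof}

\end{document}
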